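\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm}
\usepackage{mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\w}{\omega}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\bS}{\mathbf{\Sigma}^1_1}
\newcommand{\bD}{\mathbf{\Delta}^1_1}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Classifying uncountable abelian groups]{Classifying uncountable abelian groups \\ is as difficult as possible}
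\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the isomorphism problem for uncountable abelian groups without assuming $V=L$. We prove in ZFC that if $\kappa$ is uncountable and $\kappa^{<\kappa}=\kappa$, then every analytic equivalence relation on $2^\kappa$ is continuously reducible to isomorphism of torsion-free abelian groups of size~$\kappa$, and hence to isomorphism of graphs. If $\kappa$ is $\aleph_1$ or~$\aleph_2$, or is any $\aleph_n$ under GCH, the groups can be taken to be almost free. We also prove that under the proper forcing axiom, the set of free abelian groups of size~$\aleph_2$ is $\Sigma^1_1$-complete.
\end{abstract}

\maketitle

\section{Introduction}

How hard is it to tell whether two uncountable abelian groups are isomorphic? Does it help to know that all of their smaller subgroups are free? In the constructible universe, the problem is already as hard as it could be when one of the two groups is free. Greenberg, Turetsky and Westrick~\cite{GTW} proved that if $V=L$ and $\kappa$ is regular, uncountable and not weakly compact, then the free abelian groups of size~$\kappa$ form a $\bS$-complete set. They asked what happens if $V\ne L$, singling out $\aleph_1$, and $\aleph_2$ under the proper forcing axiom (PFA). They also asked what can be said about more complicated groups.

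The hypothesis $V=L$ cannot simply be dropped from their theorem. The obstruction to the freeness of an almost free group is a stationary set, and stationarity can be made simple by forcing. If CH holds and there is a canary tree~\cite{MS,HR}, then the free groups of size~$\aleph_1$ form a $\bD$ set (see~\cite{MV}). The forcing of Friedman, Wu and Zdomskyy~\cite{FWZ} has the same effect at any given successor cardinal. So it was conceivable that the difficulty of classifying groups which are close to free is a feature of particular universes.

We show that it is not. The known completeness proofs in~$L$ reflect the \emph{absence} of a witness to a stationary set of levels. We instead build groups whose isomorphisms yield the witnesses themselves. Isomorphisms can be composed and inverted, and witnesses in general cannot, so we work with words in approximations to witnesses. The argument then rests on the following difference between $\w$ and uncountable regular cardinals.

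\begin{example}\label{ex:words}
Let $F_n$ be the non-abelian free group on $a_0,\dots,a_n$. Map $F_{n+1}$ onto $F_n$ by sending $a_{n+1}$ to $a_n$ and fixing the other generators. The products of commutators
\[ w_n=[a_0,a_1][a_1,a_2]\cdots[a_{n-1},a_n] \]
form a coherent sequence whose limit is an infinite word. Now consider any inverse system of free groups in which generators are sent to generators, but which is indexed by~$\w_1$. Along a coherent sequence the lengths of the reduced words cannot decrease, so they are eventually constant. From then on the individual letters cohere, and the limit is a \emph{finite} word in coherent sequences of generators.
\end{example}

\subsection*{Descriptive set theory at uncountable cardinals}

We work in ZFC. Throughout, $\kappa$ is an uncountable cardinal such that $\kappa^{<\kappa}=\kappa$; in particular $\kappa$ is regular. This is the standing assumption of generalised descriptive set theory~\cite{FHK}. For regular~$\kappa$ it follows from the assumption, underlying $\kappa$-computability, that $H(\kappa)$ can be listed in order-type~$\kappa$.

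A basic open subset of $2^\kappa$ or $\kappa^\kappa$ is obtained by fixing a proper initial segment. A set $X\subseteq(2^\kappa)^n$ is \emph{analytic}, or~$\bS$, if it is the projection of a closed subset of $(2^\kappa)^n\times\kappa^\kappa$. Thus there is a \emph{tree} $T\subseteq\bigcup_{\alpha<\kappa}(2^\alpha)^n\times\kappa^\alpha$, closed under restriction, such that $\bar x\in X$ if and only if $(\bar x,z)$ is in the set $[T]$ of branches of length~$\kappa$ for some~$z$. We identify a structure with universe~$\kappa$ with an element of~$2^\kappa$.

A $\bS$ set is \emph{complete} if every $\bS$ set is a continuous preimage of it. A $\bS$ equivalence relation~$E'$ is a \emph{complete equivalence relation} if for every $\bS$ equivalence relation~$E$ on~$2^\kappa$ there is a continuous~$f$ such that $x\mathrel{E}y$ if and only if $f(x)\mathrel{E'}f(y)$. Complete quasi-orders are defined in the same way.

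Being a complete equivalence relation is a much stronger property than being a complete set of pairs. Isomorphism of countable torsion-free abelian groups is a complete set by Downey and Montalb\'an~\cite{DM}. It is maximal among isomorphism relations by Paolini and Shelah~\cite{PS}; see also~\cite{CHT}. But no isomorphism relation on countable structures is a complete equivalence relation, because each of its classes is Borel.

At uncountable cardinals, isomorphism can be complete. Under $V=L$ this was shown by Fokina, Friedman, Knight and Miller~\cite{FFKM} for computable structures on~$\w_1$, and by Hyttinen and Kulikov~\cite{HK} in the present setting. Further results use $V=L$, large cardinals, or reflection principles which can be forced~\cite{HKM,AHKM,FMR}. It has been asked whether isomorphism of graphs can consistently fail to be complete; see for example~\cite{HKM}. More is known about embeddability. It is a complete quasi-order in ZFC, by Mildenberger and Motto Ros~\cite{MMR} for graphs and by Calderoni~\cite{Cal} for torsion-free abelian groups.

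\subsection*{The isomorphism problem}

Our main theorem treats isomorphism and embeddability together.

\begin{theorem}\label{thm:main}
Let $\preceq$ be a $\bS$ quasi-order on~$2^\kappa$, and let $E$ be a $\bS$ equivalence relation on~$2^\kappa$ contained in~$\preceq$. There is a continuous map $x\mapsto G_x$ from $2^\kappa$ to the torsion-free abelian groups with universe~$\kappa$ such that for all $x$ and~$y$:
\begin{enumerate}
\item $x\mathrel{E}y$ if and only if $G_x\cong G_y$;
\item $x\preceq y$ if and only if $G_x$ embeds into $G_y$.
\end{enumerate}
\end{theorem}

We may take $\preceq$ to be $E$. Since groups can be coded continuously by graphs in the usual way, we obtain:

\begin{corollary}\label{cor:complete}
Isomorphism of torsion-free abelian groups of size~$\kappa$ is a complete $\bS$ equivalence relation. So is isomorphism of graphs of size~$\kappa$.
\end{corollary}

In particular the analogue of the Paolini--Shelah theorem holds at~$\kappa$. Unlike in the countable case, bi-embeddability of structures of size~$\kappa$ is reducible to isomorphism.

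The closest precursor of our coding that we know of is due to Shelah and V\"ais\"anen~\cite{SV}. In order to count $L_{\infty\kappa}$-equivalent models at a weakly compact cardinal, they turned a $\Sigma^1_1$ equivalence relation into a family of models, using compositions of partial maps attached to witnesses. On the algebraic side we adapt techniques from the construction of rigid modules~\cite{Sh44} and of groups with trivial dual~\cite{Eda,Sh883,GS}.

\subsection*{Almost free groups}

From now on groups are abelian, unless we say otherwise. For uncountable~$\lambda$, a group is \emph{$\lambda$-free} if its subgroups of size less than~$\lambda$ are free. A $\kappa$-free group of size~$\kappa$ is \emph{almost free}. A $\kappa$-free group~$G$ is \emph{strongly $\kappa$-free} if every subset of size less than~$\kappa$ lies in a subgroup~$K$ of size less than~$\kappa$ such that $G/K$ is $\kappa$-free. For groups of size~$\kappa$, this is the same as being $L_{\infty\kappa}$-equivalent to the free group of size~$\kappa$; see~\cite{EM}.

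Let $\beth_0(\aleph_1)=\aleph_1$ and $\beth_{m+1}(\aleph_1)=2^{\beth_m(\aleph_1)}$.

\begin{theorem}\label{thm:almost}
The groups in Theorem~\ref{thm:main} can be taken to be:
\begin{enumerate}
\item $\aleph_n$-free, for any given $n\ge1$ such that $\beth_{n-1}(\aleph_1)\le\kappa$;
\item strongly $\kappa$-free, if weak diamond holds on some non-reflecting stationary subset of~$\kappa$ consisting of ordinals of cofinality~$\w$.
\end{enumerate}
\end{theorem}

By (1), the groups can always be made $\aleph_1$-free. They can be made almost free if $\kappa$ is $\aleph_1$ or~$\aleph_2$, and under GCH if $\kappa$ is any~$\aleph_n$. The hypothesis of~(2) holds when $\kappa=\aleph_1$, by Devlin and Shelah~\cite{DS}. In~$L$ it holds unless $\kappa$ is weakly compact~\cite{Jensen}. Some hypothesis is needed, since at a weakly compact cardinal all almost free groups are free. For an earlier non-classification theorem for almost free groups, proved from~$\diamondsuit$, see~\cite{EFS}.

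We get a ZFC counterpart of the completeness theorem of~\cite{GTW}, at the price of replacing the free group by another group.

\begin{corollary}\label{cor:single}
There is an $\aleph_1$-free group of size~$\kappa$ whose copies form a $\bS$-complete set. If $\kappa\le\aleph_2$, or if GCH holds and $\kappa<\aleph_\w$, there is an almost free one.
\end{corollary}

\subsection*{Free groups under the proper forcing axiom}

For the free group itself, we settle the case of PFA raised in~\cite{GTW}. Recall that PFA implies $2^{\aleph_1}=\aleph_2$. As in that paper, \emph{$\kappa$-computable} means $\Delta_1$-definable over $H(\kappa)$ with parameters. A set is (lightface) $\Sigma^1_1$ if it consists of those~$x$ for which $(H(\kappa);\in,x,Y)\models\varphi$ for some $Y\subseteq\kappa$, where $\varphi$ is first-order with parameters in~$H(\kappa)$.

\begin{theorem}[PFA]\label{thm:pfa}
The set of free abelian groups with universe~$\w_2$ is $\bS$-complete. Moreover, every lightface $\Sigma^1_1$ subset of $2^{\w_2}$ is reducible to it by an $\w_2$-computable map.
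\end{theorem}

So PFA gives the same answer as $V=L$, with guessing models taking the place of fine structure. The proof shows that under PFA the nonstationary ideal on~$\w_2$, even restricted to ordinals of cofinality~$\w_1$, is not $\Delta_1$-definable over $H(\w_3)$. In contrast, Cox and L\"ucke~\cite{CL} showed that $\mathrm{MM}^{++}$ does not decide the corresponding question for cofinality~$\w$.

\subsection*{Questions}

Our methods leave the following open.
\begin{enumerate}
\item Suppose that some almost free group of size~$\kappa$ is not free. Must isomorphism of almost free groups of size~$\kappa$ be a complete equivalence relation?
\item The proof of Theorem~\ref{thm:main} uses a partition into $\kappa$ many stationary sets. Does the theorem have a lightface version whenever $H(\kappa)$ has a $\kappa$-computable listing?
\item Does PFA, together with $2^{\aleph_2}=\aleph_3$, decide the complexity of freeness at~$\aleph_3$?
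\end{enumerate}


\section{Preliminaries}

A general reference for the algebra is~\cite{EM}. For a prime~$p$, we write $\Z_p$ for the $p$-adic integers and $\Z_{(p)}=\Q\cap\Z_p$ for the rationals whose denominators are prime to~$p$. We call a $p$-adic integer \emph{irrational} if it is not in~$\Q$.

\subsection{Chains and extensions}

We use the following standard facts without comment.

\begin{fact}
Subgroups of free groups are free, and an extension of a free group by a free group is free. If a continuous increasing chain of groups starts with~$0$ and has free successive quotients, then its union is free; a basis is obtained by lifting bases of the quotients.
\end{fact}

\begin{lemma}\label{lem:extension}
Let $F$ be a free subgroup of~$G$. If $G/F$ is a direct sum of $\lambda$-free groups, then $G$ is $\lambda$-free. If $G/F$ is a direct sum of strongly $\kappa$-free groups, then $G$ is strongly $\kappa$-free.
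\end{lemma}

\begin{proof}
Let $K\subseteq G$ be a subgroup of size less than~$\lambda$. Its image in $G/F$ lies in the direct sum of its projections to the summands, and so is free. Since $K\cap F$ is free, so is~$K$.

For the second statement, let $Z\subseteq G$ have size less than~$\kappa$. Working in each of the summands to which $Z$ has a nonzero projection, we find a subgroup $\bar K\subseteq G/F$ of size less than~$\kappa$, containing the image of~$Z$, such that $(G/F)/\bar K$ is a direct sum of $\kappa$-free groups. As $\bar K$ is free, it lifts isomorphically to some $K_1\subseteq G$. There is a direct summand $F_0$ of~$F$, of size less than~$\kappa$, such that $Z\subseteq F_0\oplus K_1$. The group $G/(F_0\oplus K_1)$ contains a copy of the free group $F/F_0$ with quotient $(G/F)/\bar K$. It is $\kappa$-free by the first statement.
\end{proof}

\subsection{Systems of subgroups}

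We pass from relations to groups by way of free groups with distinguished summands.

\begin{definition}
An \emph{$I$-system} is a tuple $\FF=(F,\seq{F_i}_{i\in I})$, where $F$ is a free group and each $F_i$ is a subgroup such that $F/F_i$ is free. A \emph{morphism} $\FF\to\FF'$ is a homomorphism $F\to F'$ which maps each $F_i$ into~$F'_i$. An \emph{embedding} is an injective morphism, and an \emph{isomorphism} is a bijective morphism whose inverse is a morphism.
\end{definition}

The size of $\FF$ is that of~$F$. We say that $\FF$ is the union of a chain of systems if $F$ and each~$F_i$ are the unions of the corresponding groups in the chain.

\begin{definition}\label{def:coding}
A functor $\Phi$ from $I$-systems to $I'$-systems, or to groups, is a \emph{coding} if:
\begin{enumerate}
\item[(i)] it sends embeddings to embeddings and preserves unions of chains;
\item[(ii)] if $\Phi(\FF)$ embeds into $\Phi(\FF')$ then $\FF$ embeds into~$\FF'$, and if $\Phi(\FF)\cong\Phi(\FF')$ then $\FF\cong\FF'$;
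\item[(iii)] if $|\FF|\le\kappa$ then $|\FF|\le|\Phi(\FF)|\le\kappa$.
\end{enumerate}
\end{definition}

A composition of codings is a coding.

\subsection{Continuity}

The next lemma lets us ignore the universes of the groups that we build.

\begin{lemma}\label{lem:continuity}
Suppose that we are given groups $G_s$ of size at most~$\kappa$ for $s\in2^{\le\kappa}$, with commuting embeddings $G_s\to G_t$ for $s\subseteq t$. Suppose that for each $x\in2^\kappa$, the group $G_x$ has size~$\kappa$ and is the union of the images of the groups $G_{x\rest\alpha}$, $\alpha<\kappa$. Then there is a continuous map sending each $x\in 2^\kappa$ to a copy of $G_x$ with universe~$\kappa$.
\end{lemma}

\begin{proof}
Fix surjections $g_s\colon\kappa\to G_s$ for $s\in2^{<\kappa}$, and a listing $\seq{(\alpha_\xi,\beta_\xi)}_{\xi<\kappa}$ of $\kappa\times\kappa$. List $G_x$ by taking the image of $g_{x\rest\alpha_\xi}(\beta_\xi)$ as entry~$\xi$. Deleting repetitions gives a bijection between $\kappa$ and~$G_x$, and so a copy of $G_x$ on~$\kappa$. A bounded part of the table of this copy is determined by the equations which hold among boundedly many entries of the list. If $\alpha<\kappa$ bounds the corresponding ordinals~$\alpha_\xi$, then these equations can be evaluated in $G_{x\rest\alpha}$, and so depend only on $x\rest\alpha$.
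\end{proof}


\section{Coding relations into systems}

In this section we prove the analogue of Theorem~\ref{thm:main} for systems. We first allow $\kappa$ many distinguished subgroups, and then reduce their number to~$\aleph_0$.

\subsection{Paths of witnesses}

Fix $E$ and $\preceq$ as in Theorem~\ref{thm:main}, and trees $T^E$ and $T^\preceq$ which project to them. For either tree~$T$, let $T_\alpha$ be the set of its elements of length~$\alpha$, and let $T_\kappa=[T]$.

For each $\alpha\le\kappa$ we define a directed multigraph with vertex set~$2^\alpha$. Its edges, which we call \emph{letters of level~$\alpha$}, are the following.
\begin{itemize}
\item For each $(s,t,u)\in T^E_\alpha$, there is a letter $(s,t,u)^+$ from $s$ to~$t$ and a letter $(s,t,u)^-$ from $t$ to~$s$. These two letters are inverse to each other.
\item For each $(s,t,u)\in T^\preceq_\alpha$, there is a \emph{starred} letter $(s,t,u)^*$ from $s$ to~$t$. No letter is inverse to it.
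\end{itemize}
A \emph{path of level~$\alpha$} is a finite directed walk in this graph in which no two consecutive letters are inverse to each other. There is an empty path at each vertex.

Any walk can be read as a word in the non-abelian free group generated by the letters of sign $+$ or~$*$. Reducing this word gives a path with the same endpoints, and never cancels a starred letter. If $w$ ends where $w'$ starts, we write $w\cdot w'$ for the reduced concatenation.

Let $\alpha\le\beta\le\kappa$. We restrict a letter of level~$\beta$ to level~$\alpha$ by restricting $s$, $t$ and~$u$ and keeping the sign. For a path~$w$ of level~$\beta$, let $w|\alpha$ be the result of restricting its vertices and letters, and then reducing. Restriction induces a homomorphism between the free groups, so
\begin{equation}\label{eq:restrict}
(w|\beta)|\alpha=w|\alpha \qquad\text{and}\qquad (w\cdot w')|\alpha=(w|\alpha)\cdot(w'|\alpha)
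\end{equation}
whenever the left-hand sides are defined. The paths $w$ and $w|\alpha$ have the same number of starred letters.

If there is a path of level~$\kappa$ from $x$ to~$y$, then $x\preceq y$, because $\preceq$ is a quasi-order containing the symmetric relation~$E$. If this path has no starred letters, then $x\mathrel{E}y$.

\begin{lemma}\label{lem:thread}
Let $\alpha_0<\kappa$. Suppose that $w_\alpha$ is a path of level~$\alpha$ for each $\alpha\in[\alpha_0,\kappa)$, and that $w_\beta|\alpha=w_\alpha$ whenever $\alpha_0\le\alpha\le\beta<\kappa$. Then there is a path $w$ of level~$\kappa$ such that $w|\alpha=w_\alpha$ for all $\alpha\in[\alpha_0,\kappa)$.
\end{lemma}

\begin{proof}
The length of $w_\alpha$ is a non-decreasing function of~$\alpha$. Since $\cf(\kappa)>\w$, it is constant from some $\alpha_1$ onwards. So if $\alpha_1\le\alpha\le\beta$, no cancellation occurs in computing $w_\beta|\alpha$, and the $i$th letter of $w_\alpha$ is the restriction of the $i$th letter of~$w_\beta$. For each~$i$, the union of the $i$th letters is a branch of the relevant tree together with a sign, that is, a letter of level~$\kappa$. The vertices cohere as well, so these letters form a path~$w$. We have $w|\alpha=w_\alpha$ for $\alpha\ge\alpha_1$, and so by~\eqref{eq:restrict} for all $\alpha\ge\alpha_0$.
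\end{proof}

For $x\in2^{\le\kappa}$, let $W_x$ be the set of paths of level less than~$\kappa$ which \emph{end} at an initial segment of~$x$. Let $F_x$ be the free abelian group with basis~$W_x$. For $\alpha<\kappa$, let $\pi_\alpha$ be the idempotent endomorphism of $F_x$ which sends a path $w$ to $w|\alpha$ if the level of $w$ is at least~$\alpha$, and fixes all other paths. We let $\FF_x$ consist of $F_x$ and the following subgroups:
\begin{itemize}
\item for each $s\in2^{<\kappa}$, the span $A_s$ of the paths which \emph{start} at~$s$;
\item for each $\alpha<\kappa$, the kernel $N_\alpha$ of~$\pi_\alpha$;
\item the span $D$ of the paths which contain a starred letter.
\end{itemize}
Each of these is a direct summand. So $\FF_x$ is an $I$-system, for an index set $I$ of size~$\kappa$ which does not depend on~$x$. Since $\kappa^{<\kappa}=\kappa$, the size of $\FF_x$ is at most~$\kappa$. If $x\in2^\kappa$ then $\FF_x$ has size exactly~$\kappa$, and is the union of the chain $\seq{\FF_{x\rest\alpha}}_{\alpha<\kappa}$.

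\begin{proposition}\label{prop:paths}
Let $x,y\in2^\kappa$. Then $x\preceq y$ if and only if $\FF_x$ embeds into~$\FF_y$, and $x\mathrel{E}y$ if and only if $\FF_x\cong\FF_y$.
\end{proposition}

\begin{proof}
Let $e$ be a letter of level~$\kappa$ from $x$ to~$y$. Send each $w\in W_x$, of level~$\alpha$ say, to $w\cdot(e|\alpha)\in W_y$. This map preserves starting vertices, and is injective by cancellation in the free group. It commutes with each $\pi_\alpha$ by~\eqref{eq:restrict}, and it removes no starred letters. So it induces an embedding $\FF_x\to\FF_y$. If $e$ is not starred, then the inverse letter induces the inverse morphism. This proves both implications from left to right.

\smallskip

Now let $\varphi\colon\FF_x\to\FF_y$ be an embedding. Let $o_\alpha$ be the empty path at $x\rest\alpha$, and let $a_\alpha=\varphi(o_\alpha)$. Since $\varphi$ respects $A_{x\rest\alpha}$, the element $a_\alpha$ is a nonzero linear combination of paths from $x\rest\alpha$ to $y\rest\alpha$. Let $\supp a_\alpha$ be the finite set of paths which occur in it.

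If $\alpha\le\beta$ then $o_\beta-o_\alpha\in N_\alpha$. Hence $a_\beta-a_\alpha\in N_\alpha$, that is,
\[ \pi_\alpha(a_\beta)=a_\alpha. \]
So every element of $\supp a_\alpha$ is of the form $w|\alpha$ for some $w\in\supp a_\beta$. The size of $\supp a_\alpha$ is therefore non-decreasing, and so constant from some $\alpha_0$ onwards. For $\alpha_0\le\alpha\le\beta$, the map $w\mapsto w|\alpha$ must then be a bijection from $\supp a_\beta$ to $\supp a_\alpha$.

Pick $v\in\supp a_{\alpha_0}$. For $\alpha\ge\alpha_0$, let $w_\alpha$ be the unique element of $\supp a_\alpha$ such that $w_\alpha|\alpha_0=v$. By uniqueness, these paths cohere. Lemma~\ref{lem:thread} gives a path $w$ of level~$\kappa$ from $x$ to~$y$ such that $w|\alpha_0=v$. Hence $x\preceq y$.

Suppose finally that $\varphi$ is an isomorphism. As $o_{\alpha_0}\notin D$, we have $a_{\alpha_0}\notin D$, so we can pick $v$ with no starred letters. Then $w$ has none either, and $x\mathrel{E}y$.
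\end{proof}

\subsection{Reducing to countably many subgroups}

Call a system \emph{prime-indexed} if its index set is the set of primes and $F_2=F_3=F$. Any countable list of distinguished subgroups can be put in this form by adding the whole group twice, and this does not change the morphisms.

\begin{proposition}\label{prop:countable}
If $|I|=\kappa$, then there is a coding of $I$-systems by prime-indexed systems.
\end{proposition}

The plan is to name each index by a stationary set, as in Shelah's construction of rigid groups~\cite{Sh44}. We place a copy of $F$ at every ordinal. A rank function prevents morphisms from moving a copy down, and ladders prevent them from moving it up at closure points. We only use one fixed family of stationary sets, so the complexity of stationarity plays no role.

\begin{proof}
Let $S=\{\delta<\kappa:\cf(\delta)=\w\}$. For each $\delta\in S$ fix a strictly increasing sequence $\seq{\delta[n]}_{n<\w}$ cofinal in~$\delta$. By Solovay's splitting theorem, there is a function $\ell\colon S\to I$ such that $\ell^{-1}\{i\}$ is stationary for every $i\in I$. Let $\Delta$ be the set of finite strictly decreasing sequences of ordinals below~$\kappa$. For nonempty $d\in\Delta$ let $\rk(d)$ be the last entry of~$d$, and let $\rk(\emptyset)=\kappa$.

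Given an $I$-system~$\FF$, let
\[ M=\bigoplus_{d\in\Delta}Fe_d \qquad\text{and}\qquad L=\bigoplus_{\delta\in S}F_{\ell(\delta)}e_{\seq{\delta}}\subseteq M, \]
where each $Fe_d$ is a copy of~$F$. Define endomorphisms $\partial$ and $\tau_n$ (for $n<\w$) of~$M$ by
\[ \partial(ve_{d^\frown\alpha})=ve_d, \qquad\qquad \tau_n(ve_{\seq{\delta}})=ve_{\seq{\delta[n]}}\quad(\delta\in S), \]
letting them vanish on the summands not mentioned. The system $\FF^*$ has underlying group $M\oplus M$. Its distinguished subgroups are $M\oplus0$, $0\oplus M$, $L\oplus0$, and the graphs of the identity, of~$\partial$ and of each~$\tau_n$. All the quotients are free. We regard $\FF^*$ as prime-indexed.

A morphism $\FF\to\FF'$ induces a morphism $\FF^*\to(\FF')^*$ by acting on each copy of~$F$. Conditions (i) and~(iii) of Definition~\ref{def:coding} are clear.

\smallskip

For (ii), note that any morphism $\FF^*\to(\FF')^*$ has the form $\theta\oplus\theta$, where $\theta\colon M\to M'$ maps $L$ into~$L'$ and commutes with $\partial$ and with each~$\tau_n$. Define $M^0=M$ and $M^{\gamma+1}=\partial M^\gamma$, and take intersections at limit ordinals. A sequence $d$ has an immediate extension in~$\Delta$ of rank at least~$\gamma$ if and only if $\rk(d)>\gamma$. So by induction on $\gamma\le\kappa$,
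\[ M^\gamma=\bigoplus\{Fe_d:\rk(d)\ge\gamma\}. \]
Also by induction, $\theta$ maps $M^\gamma$ into $(M')^\gamma$. Taking $\gamma=\kappa$, we get a homomorphism $\psi\colon F\to F'$ such that $\theta(ve_\emptyset)=\psi(v)e_\emptyset$.

We claim that $\psi$ is a morphism. Let $v\in F_i$. There are club many $\delta<\kappa$ such that for all $\alpha<\delta$, the element $\theta(ve_{\seq{\alpha}})$ involves only sequences of ordinals below~$\delta$. Choose such a $\delta\in S$ with $\ell(\delta)=i$. Since $ve_{\seq{\delta}}\in L\cap M^\delta$, we can write
\[ \theta(ve_{\seq{\delta}})=\sum_{\gamma\in Z}v_\gamma e_{\seq{\gamma}}, \]
where $Z\subseteq S\setminus\delta$ is finite and $0\ne v_\gamma\in F'_{\ell(\gamma)}$. Take $n$ so large that the ordinals $\gamma[n]$, for $\gamma\in Z$, are distinct, and that $\gamma[n]\ge\delta$ for all $\gamma\in Z$ greater than~$\delta$. Applying $\tau_n$ gives
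\[ \theta(ve_{\seq{\delta[n]}})=\sum_{\gamma\in Z}v_\gamma e_{\seq{\gamma[n]}}. \]
By the choice of~$\delta$, this forces $Z\subseteq\{\delta\}$. So $\theta(ve_{\seq{\delta}})=v'e_{\seq{\delta}}$ for some $v'\in F'_i$. Applying $\partial$ shows that $\psi(v)=v'$, which proves the claim.

If $\theta$ is injective then so is~$\psi$. If $\theta\oplus\theta$ is an isomorphism, then the claim applied to $\theta^{-1}$ shows that $\psi$ is an isomorphism.
\end{proof}


\section{Coding systems into groups}

The usual way to make a subgroup $F_p$ recognisable is to make its elements infinitely divisible by~$p$. This destroys freeness already in rank one. We instead attach to each element of $F_p$ a group which has the same effect on homomorphisms into~$\Z_{(p)}$, but whose small subgroups are free.

\subsection{Marking subgroups}

\begin{definition}
Let $p$ be a prime. A \emph{$p$-marker} is a group~$H$ with an element~$h$ of infinite order such that, writing $\bar H=H/\Z h$:
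\begin{enumerate}
\item[(a)] $\bar H$ is torsion-free, and $\bar H\otimes\Z[1/p]$ is a free $\Z[1/p]$-module;
\item[(b)] every homomorphism $H\to\Z_{(p)}$ sends $h$ to~$0$.
\end{enumerate}
We call the marker $\lambda$-free, or strongly $\kappa$-free, if $\bar H$ is.
\end{definition}

\begin{proposition}\label{prop:marking}
Suppose that for each prime~$p$ there is a $p$-marker $(H_p,h_p)$ of size at most~$\kappa$. Then there is a coding of prime-indexed systems by torsion-free groups. If all the markers are $\lambda$-free, or all are strongly $\kappa$-free, then so are the resulting groups.
\end{proposition}

\begin{proof}
Given a prime-indexed system~$\FF$, let $G=G(\FF)$ be the quotient of
\[ F\oplus\bigoplus_p\,(F_p\otimes H_p) \]
obtained by identifying $v$ with $v\otimes h_p$ for all $p$ and all $v\in F_p$. Let $K_p$ be the image of $F_p\otimes H_p$ in~$G$. Since $F_p$ is free, the map $v\mapsto v\otimes h_p$ is injective. It follows that $F$ embeds into~$G$, and that
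\begin{equation}\label{eq:pushout}
K_p\cap F=F_p \qquad\text{and}\qquad G/F\cong\bigoplus_p\,(F_p\otimes\bar H_p).
\end{equation}
Both $K_2$ and $K_3$ contain~$F$, and their images in $G/F$ meet trivially, so $K_2\cap K_3=F$. The group $G/F$ is a direct sum of copies of the groups~$\bar H_p$. So $G$ is torsion-free, and the statements about freeness follow from Lemma~\ref{lem:extension}.

A morphism $\psi\colon\FF\to\FF'$ induces a homomorphism $G(\FF)\to G(\FF')$, which acts as $\psi$ on~$F$ and as $\psi\otimes1$ on each $F_p\otimes H_p$. If $\psi$ is injective, then so is the induced map on the quotients in~\eqref{eq:pushout}, because torsion-free groups are flat. So the homomorphism itself is injective. The construction preserves unions of chains, and the condition on sizes is clear.

\smallskip

It remains to verify condition (ii) of Definition~\ref{def:coding}. The group $G/K_p$ contains a copy of the free group $F/F_p$, with quotient $\bigoplus_{q\ne p}F_q\otimes\bar H_q$. If $q\ne p$ then $\Z[1/q]\subseteq\Z_{(p)}$, so $\bar H_q\otimes\Z_{(p)}$ is a free $\Z_{(p)}$-module by~(a). Hence $G/K_p$ is torsion-free and $(G/K_p)\otimes\Z_{(p)}$ is a free $\Z_{(p)}$-module. In particular, the homomorphisms $G/K_p\to\Z_{(p)}$ separate points.

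Let $\varphi$ be any homomorphism from $G$ to $G'=G(\FF')$, and let $v\in F_p$. Consider the homomorphism $H_p\to G'/K'_p$ given by $a\mapsto\varphi(v\otimes a)+K'_p$. By~(b) and the previous paragraph, it sends $h_p$ to~$0$. That is, $\varphi(F_p)\subseteq K'_p$. Taking $p=2$ and $p=3$ gives $\varphi(F)\subseteq F'$, and then $\varphi(F_p)\subseteq K'_p\cap F'=F'_p$ for every~$p$. So $\varphi$ restricts to a morphism $\FF\to\FF'$. This is an embedding if $\varphi$ is injective. If $\varphi$ is an isomorphism, then the restriction of $\varphi^{-1}$ is the inverse morphism.
\end{proof}

\subsection{A template for markers}

Fix a prime~$p$. Suppose that we are given sets $X$ and~$J$ and, for each $j\in J$:
\begin{itemize}
\item pairwise disjoint finite sets $X_{j,k}\subseteq X$, for $k<\w$; and
\item a $p$-adic integer $\xi_j=\sum_k c_{j,k}p^k$, where $0\le c_{j,k}<p$.
\end{itemize}
Let $H$ be the group generated by~$h$, the elements of~$X$, and elements $y_{j,k}$ for $j\in J$ and $k<\w$, subject to the relations
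\begin{equation}\label{eq:relations}
p\,y_{j,k+1}=y_{j,k}+\sum_{b\in X_{j,k}}b+c_{j,k}h.
\end{equation}

The formal expressions $p\,y_{j,k+1}-y_{j,k}$ are linearly independent. So a combination of relators in which no generator $y_{j,k}$ with a given~$j$ survives uses no relator with that~$j$. This has two consequences.

First, $h$ and $X$ freely generate a subgroup of~$H$, and the quotient is a direct sum of copies of $\Z[1/p]$. So $h$ has infinite order and $\bar H$ is torsion-free. After inverting~$p$, the relations merely define each $y_{j,k+1}$, so $\bar H\otimes\Z[1/p]$ is free on $X\cup\{y_{j,0}:j\in J\}$. Thus (a) holds.

Second, suppose that $J'\subseteq J$, and that $Y\subseteq X$ contains $X_{j,k}$ for all $j\in J'$ and all~$k$. Let $\bar H(Y,J')$ be the subgroup of $\bar H$ generated by $Y$ and the $y_{j,k}$ for $j\in J'$. Then $\bar H(Y,J')$ is presented by these generators and the relations~\eqref{eq:relations} for $j\in J'$, with $h=0$.

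\begin{lemma}\label{lem:irrational}
Suppose that for every $f\colon X\to\Z_{(p)}$ and every nonzero $a\in\Z_{(p)}$, there is some $j\in J$ for which the $p$-adic integer
\begin{equation}\label{eq:sum}
a\xi_j+\sum_{k<\w}p^k\sum_{b\in X_{j,k}}f(b)
\end{equation}
is irrational. Then $(H,h)$ is a $p$-marker.
\end{lemma}

\begin{proof}
Let $f\colon H\to\Z_{(p)}$ be a homomorphism and let $a=f(h)$. Apply $f$ to~\eqref{eq:relations}, multiply by~$p^k$, and sum over~$k$ in~$\Z_p$. The sum telescopes, and shows that \eqref{eq:sum} equals the rational number $-f(y_{j,0})$ for every~$j$. So $a=0$.
\end{proof}

\subsection{Building $\aleph_n$-free markers}

The following is a variant of Shelah's construction of $\aleph_n$-free groups with trivial dual~\cite{Sh883}. The guessing argument and the ordering claim in the proof come from there and from~\cite{GS}. In the first coordinate we use a counting argument instead of guessing, to keep the size down to~$\aleph_1$; compare~\cite{Eda}.

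\begin{proposition}\label{prop:alephn}
For each prime~$p$ and each $n\ge1$, there is an $\aleph_n$-free $p$-marker of size $\beth_{n-1}(\aleph_1)$.
\end{proposition}

\begin{proof}
Let $J_1\subseteq2^\w$ have size~$\aleph_1$. For $2\le m\le n$, let $\Lambda_m$ be the set of all functions from $J_{m-1}$ to~$\Z_{(p)}$, and let $J_m=J_{m-1}\times(\Lambda_m)^\w$. Let $J=J_n$. It has size $\beth_{n-1}(\aleph_1)$, and its elements are $n$-tuples $\eta=(\eta_1,\dots,\eta_n)$ of infinite sequences.

Let $\eta^{m,k}$ be the tuple obtained from $\eta$ by replacing $\eta_m$ by $\eta_m\rest k$. Note that this tuple determines $m$ and~$k$. Let $X$ be the set of all such tuples, and let
\[ X_{\eta,k}=\{\eta^{1,k},\dots,\eta^{n,k}\}. \]

Fix a function $g\colon J_1\to\Z_{(p)}\setminus\{0\}$ which takes each value uncountably often. For $\nu\in J_1$ let $\zeta(\nu)=\sum_k\nu(k)p^k$. Since $a\Z_p+\Z=\Z_p$ for all nonzero $a\in\Z_{(p)}$, for each $\eta\in J$ we can choose $\xi_\eta\in\Z_p$ such that
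\begin{equation}\label{eq:xi}
g(\eta_1)\xi_\eta+\sum_{k<\w}p^k\sum_{m=2}^n\eta_m(k)(\eta_1,\dots,\eta_{m-1})\ \in\ \zeta(\eta_1)+\Z.
\end{equation}
Let $H$ be given by the template.

\medskip

\noindent\textit{$H$ is a marker.} Let $f$ and $a$ be as in Lemma~\ref{lem:irrational}. Define $\eta_n,\eta_{n-1},\dots,\eta_2$ in this order, each by recursion on~$k$: let $\eta_m(k)\in\Lambda_m$ be the function
\[ (\nu_1,\dots,\nu_{m-1})\mapsto f(\nu_1,\dots,\nu_{m-1},\eta_m\rest k,\eta_{m+1},\dots,\eta_n). \]
Then for any choice of $\eta_1\in J_1$, we have $f(\eta^{m,k})=\eta_m(k)(\eta_1,\dots,\eta_{m-1})$ for all $m\ge2$ and all~$k$. So if $g(\eta_1)=a$, then by~\eqref{eq:xi} the number~\eqref{eq:sum} for $j=\eta$ differs by an integer from
\[ \sigma(\eta_1)=\zeta(\eta_1)+\sum_{k<\w}p^kf(\eta_1\rest k,\eta_2,\dots,\eta_n). \]
The function $\sigma$ is injective. Indeed, if $\nu$ and $\nu'$ first differ at~$k$, then the two series on the right agree modulo $p^{k+1}$, while $\zeta(\nu)$ and $\zeta(\nu')$ do not. So $\sigma$ takes an irrational value on the uncountable set $g^{-1}\{a\}$, as required.

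\medskip

\noindent\textit{An ordering claim.} Let $J'\subseteq J$ have size at most~$\aleph_r$, and suppose that each $\eta\in J'$ is assigned a set $u(\eta)\subseteq\{1,\dots,n\}$ with more than $r$ elements. We claim that there is a well-ordering of~$J'$ such that for every $\eta\in J'$, there is some $m\in u(\eta)$ and some $k_0$ with $\eta^{m,k}\ne\nu^{m,k}$ for all $k\ge k_0$ and all $\nu$ preceding~$\eta$.

We use induction on~$r$. If $r=0$, any ordering of type at most~$\w$ will do, with any $m\in u(\eta)$, since $\eta$ has only finitely many predecessors. Let $r>0$. For each~$m$, write the projection of $J'$ to coordinate~$m$ as the union of a continuous increasing chain $\seq{Y_{m,\alpha}}_{\alpha<\w_r}$ of sets of size at most $\aleph_{r-1}$, starting with the empty set. Let $J'_\alpha=J'\cap\prod_mY_{m,\alpha}$; these sets form a continuous chain with union~$J'$.

For $\eta\in J'_{\alpha+1}\setminus J'_\alpha$, choose $m_0$ such that $\eta_{m_0}\notin Y_{m_0,\alpha}$, and delete $m_0$ from~$u(\eta)$. For each remaining~$m$, we have $\eta^{m,k}\ne\nu^{m,k}$ for all $k$ and all $\nu\in J'_\alpha$, because the tuples differ in coordinate~$m_0$. Now order each set $J'_{\alpha+1}\setminus J'_\alpha$ by the induction hypothesis, and concatenate these orderings. This proves the claim.

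\medskip

\noindent\textit{$\bar H$ is $\aleph_n$-free.} A subgroup of size less than~$\aleph_n$ lies in some $\bar H(Y,J')$, where $|J'|\le\aleph_{n-1}$ and $Y$ is the union of the sets $X_{\eta,k}$ for $\eta\in J'$ and $k<\w$. Order $J'$ using the claim, with $r=n-1$ and $u(\eta)=\{1,\dots,n\}$. Build $\bar H(Y,J')$ as the union of a continuous chain, adding at step~$\eta$ all the generators $y_{\eta,k}$ and~$\eta^{m,k}$.

The quotient at step~$\eta$ is presented by the new generators and the relations~\eqref{eq:relations} for~$\eta$, with $h$ and the old generators set to~$0$. Let $m$ and $k_0$ be given by the claim. For $k\ge k_0$, the generator $\eta^{m,k}$ is new and occurs only in the $k$th of these relations, which can be used to eliminate it. The relations for $k<k_0$ eliminate $y_{\eta,0},\dots,y_{\eta,k_0-1}$. No relations remain, so the quotient is free. Hence $\bar H(Y,J')$ is free.
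\end{proof}

\subsection{Building strongly $\kappa$-free markers}

A stationary set $S\subseteq\kappa$ is \emph{non-reflecting} if $S\cap\beta$ is nonstationary in~$\beta$ for every $\beta<\kappa$ of uncountable cofinality. \emph{Weak diamond} holds on~$S$ if for every $\Psi\colon2^{<\kappa}\to2$ there is a function $c\colon S\to2$ such that for all $f\in2^\kappa$, $c(\delta)=\Psi(f\rest\delta)$ for stationarily many $\delta\in S$. The same then holds for functions $f$ from $\kappa$ to a fixed countable set: code $f(\alpha)$ on the interval $[\w\alpha,\w\alpha+\w)$, and use the club of those $\delta$ with $\w\delta=\delta$.

The group below is the standard ladder system group; see~\cite{EM}.

\begin{proposition}\label{prop:diamond}
Suppose that weak diamond holds on a non-reflecting stationary set $S\subseteq\kappa$ of ordinals of cofinality~$\w$. Then for each prime~$p$ there is a strongly $\kappa$-free $p$-marker of size~$\kappa$.
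\end{proposition}

\begin{proof}
For $\delta\in S$, let $\seq{\delta[k]}_{k<\w}$ be a strictly increasing sequence of successor ordinals cofinal in~$\delta$. In the template take $X=\{b_\alpha:\alpha<\kappa\}$, $J=S$ and $X_{\delta,k}=\{b_{\delta[k]}\}$. For $\delta\in S$ and $f\colon\delta\to\Z_{(p)}$, let $\Psi(f)=1$ if and only if $\sum_kp^kf(\delta[k])$ is rational. Let $c$ be given by weak diamond. Let $\xi_\delta$ be irrational if $c(\delta)=1$, and let $\xi_\delta=0$ otherwise. If $c(\delta)=\Psi(f\rest\delta)$ and $a\ne0$, then the number~\eqref{eq:sum} for $j=\delta$ is irrational. So $H$ is a $p$-marker.

Let $\bar H_\beta=\bar H(\{b_\alpha:\alpha<\beta\},S\cap\beta)$. These groups form a continuous chain, starting with~$0$, whose union is~$\bar H$. It suffices to show that $\bar H_\beta/\bar H_\alpha$ is free whenever $\alpha<\beta<\kappa$ and $\alpha\notin S$. We use induction on~$\beta$. If $\beta$ is a limit ordinal, we pass to a closed unbounded subset of~$\beta$ which starts with~$\alpha$ and avoids~$S$. If $\beta=\gamma+1$ and $\gamma\notin S$, then $\bar H_\beta=\bar H_\gamma\oplus\Z b_\gamma$.

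Suppose that $\beta=\delta+1$ with $\delta\in S$. Let $k_0$ be least such that $\delta[k_0]\ge\alpha$. None of the ordinals $\delta[k]$ and $\delta[k]+1$ is in~$S$. So by induction, $\bar H_\delta/\bar H_\alpha$ has a basis containing $b_{\delta[k]}$ for all $k\ge k_0$. To get $\bar H_\beta/\bar H_\alpha$ we add the generators $b_\delta$ and~$y_{\delta,k}$, and the relations~\eqref{eq:relations} for~$\delta$. The relations with $k\ge k_0$ eliminate the basis elements $b_{\delta[k]}$, and the others eliminate $y_{\delta,0},\dots,y_{\delta,k_0-1}$. So this quotient is free.
\end{proof}

\subsection{Putting the codings together}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:almost}]
By Proposition~\ref{prop:alephn} with $n=1$, markers of size at most~$\kappa$ exist for all primes. Under the hypotheses of Theorem~\ref{thm:almost}, Propositions~\ref{prop:alephn} and~\ref{prop:diamond} provide markers of size at most~$\kappa$ with the required degree of freeness. Let $\Phi$ be the composition of the codings given by Propositions~\ref{prop:countable} and~\ref{prop:marking}, and let $G_x=\Phi(\FF_x)$ for $x\in2^{\le\kappa}$.

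Since $\Phi$ is a coding, it preserves and reflects both isomorphism and embeddability. So the two equivalences of Theorem~\ref{thm:main} follow from Proposition~\ref{prop:paths}. By conditions (i) and~(iii) of Definition~\ref{def:coding}, Lemma~\ref{lem:continuity} applies and gives the continuous map.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:single}]
Let $A\subseteq2^\kappa$ be a $\bS$-complete set and fix $x_0\in A$. Let $x\mathrel{E}y$ if $x=y$ or $x,y\in A$. Apply Theorems~\ref{thm:main} and~\ref{thm:almost} with $\preceq$ equal to~$E$. Then $x\in A$ if and only if $G_x\cong G_{x_0}$.
\end{proof}


\section{Identifying free groups of size $\aleph_2$}

In this section we prove Theorem~\ref{thm:pfa}. We assume PFA, and let $\kappa=\w_2$ and $S=\{\delta<\w_2:\cf(\delta)=\w_1\}$. As in~\cite{GTW}, there are two steps: reducing a $\bS$ set to nonstationarity, and reducing nonstationarity to freeness. For the first step we imitate the reflection argument which is familiar from indescribable cardinals (see~\cite{AHKM}).

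\subsection{Guessing models}

An elementary submodel $N\prec H(\theta)$ is \emph{guessing} if the following holds. Whenever $z$ is a subset of an element of~$N$, and $z\cap a\in N$ for all countable $a\in N$, there is some $z'\in N$ such that $z'\cap N=z\cap N$. We use three consequences of PFA.

\begin{fact}[PFA]\label{fact:pfa}\
\begin{enumerate}
\item (Viale and Wei\ss~\cite{VW}) For every sufficiently large regular~$\theta$, each element of $H(\theta)$ belongs to a guessing model $N\prec H(\theta)$ of size~$\aleph_1$ with $\w_1\subseteq N$.
\item (Baumgartner, Malitz and Reinhardt~\cite{BMR}) Every tree of size at most~$\aleph_1$ with no uncountable chain is a union of countably many antichains.
\item (Caicedo and Veli\v{c}kovi\'c~\cite{CV}; see also~\cite{GTW}) There is an $\w_2$-computable bijection from $\w_2$ to $H(\w_2)$.
\end{enumerate}
\end{fact}

\begin{proposition}\label{prop:guessing}
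Let $A\subseteq2^{\w_2}$ be $\bS$. There are sets $U_x\subseteq S$, for $x\in2^{\w_2}$, such that whether $\delta\in U_x$ depends only on $x\rest\delta$, and such that $x\in A$ if and only if $U_x$ is nonstationary. If $A$ is $\Sigma^1_1$, then whether $\delta\in U_x$ is $\w_2$-computable from $x\rest\delta$.
\end{proposition}

\begin{proof}
Let $T$ be a tree projecting to~$A$, and let $\seq{t_\xi}_{\xi<\kappa}$ be an $\w_2$-computable listing of $\kappa^{<\kappa}$. For $\delta\in S$, let $T_x^\delta$ be the tree of those $u\in\kappa^{<\delta}$ such that $(x\rest|u|,u)\in T$, and $u$ and all its initial segments are in $\{t_\xi:\xi<\delta\}$. Let $\delta\in U_x$ if $T_x^\delta$ has no branch of length~$\delta$.

If $(x,z)\in[T]$, then for club many~$\delta$, all proper initial segments of $z\rest\delta$ are in $\{t_\xi:\xi<\delta\}$. No such $\delta$ is in~$U_x$.

Suppose that $x\notin A$, and let $C\subseteq\w_2$ be a club. Take a guessing model~$N$ as in Fact~\ref{fact:pfa}(1) which contains $x$, $T$, $C$ and the listing. Then $\delta=N\cap\w_2$ is an ordinal, and $\delta\in C$. Note that every countable subset of $\w_2$ which belongs to~$N$ is bounded below~$\delta$. We show that $\delta\in U_x$.

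First, $\cf(\delta)=\w_1$. Otherwise let $z\subseteq\delta$ be cofinal of order-type~$\w$. It has finite intersection with each countable element of~$N$. So there is some $z'\in N$, which we may take to be a subset of~$\w_2$, such that $z'\cap\delta=z$. By elementarity $z'$ is unbounded in~$\w_2$. Then the supremum of its first $\w$ elements belongs to~$N$. But this supremum is~$\delta$, a contradiction.

Second, suppose that $z\in\kappa^\delta$ is a branch of $T_x^\delta$, and view it as a subset of $\w_2\times\w_2$. All its proper initial segments belong to~$N$, so $z\subseteq N$. If $a\in N$ is countable, then $z\cap a=(z\rest\alpha)\cap a$ for some $\alpha<\delta$, and so $z\cap a\in N$. Hence there is some $z'\subseteq\w_2\times\w_2$ in~$N$ such that $z'\cap N=z$. By elementarity $z'$ is a function from $\w_2$ to~$\w_2$. We have $(x\rest\alpha,z'\rest\alpha)\in T$ for all $\alpha\in N\cap\w_2$, and so by elementarity for all $\alpha<\w_2$. This contradicts $x\notin A$. Thus $U_x$ is stationary.

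\smallskip

Suppose now that $A$ is $\Sigma^1_1$. Then we can take $T$ to be $\w_2$-computable. Indeed, using Fact~\ref{fact:pfa}(3), code the second-order witness, together with Skolem functions for the first-order part of the definition, by one element of~$\kappa^\kappa$. Let $T_\alpha$ consist of the pairs which falsify none of the first $\alpha$ instances of the quantifier-free matrix.

The set $S$ is $\w_2$-computable with parameter~$\w_1$. Given $\delta\in S$ and $x\rest\delta$, we compute $T^\delta_x$, which is an element of $H(\w_2)$, and a cofinal set $c\subseteq\delta$ of order-type~$\w_1$. We then search simultaneously for a branch of $T_x^\delta$ of length~$\delta$, and for a partition of the nodes of $T_x^\delta$ whose length is in~$c$ into countably many antichains. By Fact~\ref{fact:pfa}(2), exactly one of the searches succeeds. This decides whether $\delta\in U_x$.
\end{proof}

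Over $H(\w_3)$, the subsets of $2^{\w_2}$ which are $\Sigma_1$-definable with parameters are exactly the $\bS$ sets, and a complete $\bS$ set is not~$\bD$ (see~\cite{FHK,CL}). So Proposition~\ref{prop:guessing} gives the statement about the nonstationary ideal made in the introduction.

\subsection{Twisting at cofinality $\w_1$}

The second step is essentially Eklof's construction of $\aleph_2$-free groups~\cite{Eklof}. We include the argument because we need its uniformity.

Fix an $\aleph_1$-free group $Q$ of size~$\aleph_1$ which is not free, for example a marker from Proposition~\ref{prop:alephn} with $n=1$. Write $Q=P/R$, where $P$ is free of rank~$\aleph_1$. The group $R$ is uncountable, as otherwise $Q$ would be the direct sum of a countable group and a free group, and so free. Let $\{r_i:i<\w_1\}$ be a basis of~$R$, and for $J\subseteq\w_1$ let $R_J$ be the span of $\{r_i:i\in J\}$.

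\begin{lemma}\label{lem:twist}
If $J\subseteq\w_1$ is countable, then $P/R_J$ is free.
\end{lemma}

\begin{proof}
Let $P_0$ be a countable direct summand of $P$ containing~$R_J$. It suffices to show that $P_0/R_J$ is free. Its subgroup $(P_0\cap R)/R_J$ lies in the free group $R/R_J$, and the quotient by this subgroup is isomorphic to a countable subgroup of~$Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pfa}]
The set of free groups is $\Sigma^1_1$, as freeness asserts the existence of a basis. For hardness, let $A$ and the sets $U_x$ be as in Proposition~\ref{prop:guessing}. For each $\delta\in S$, let $\seq{\delta[i]}_{i<\w_1}$ be the first strictly increasing sequence cofinal in~$\delta$ in the computable listing of $H(\w_2)$. We call its range the \emph{ladder} of~$\delta$.

Fix $x$ and let $U=U_x$. Let $G$ be generated by elements $b_\alpha$ for $\alpha<\w_2$, together with a copy $P^\delta$ of~$P$ for each $\delta\in U$, subject to the relations $r_i^\delta=b_{\delta[i]}$ for $\delta\in U$ and $i<\w_1$.

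Suppose that $V\subseteq U$, and that $Y\subseteq\w_2$ contains the ladders of all elements of~$V$. Since the $r_i^\delta$ are linearly independent, the subgroup generated by $\{b_\alpha:\alpha\in Y\}$ and the groups $P^\delta$ for $\delta\in V$ is presented by the relations for $\delta\in V$. If we add a new $\delta\in U$ to~$V$, and add its ladder to~$Y$, then the quotient of the new subgroup by the old one is $P/R_J$, where $J=\{i:\delta[i]\in Y\}$.

Let $G_\alpha$ be the subgroup given by $Y=\alpha$ and $V=U\cap\alpha$. These groups form a continuous chain of groups of size at most~$\aleph_1$, starting with~$0$, whose union is~$G$. If $\alpha\in U$, then $G_{\alpha+1}/G_\alpha\cong Q\oplus\Z$ is not free.

We claim that if $\alpha\notin U$ and $\alpha<\beta<\w_2$, then $G_\beta/G_\alpha$ is free. List $U\cap(\alpha,\beta)$ in order-type at most~$\w_1$. Starting from $G_\alpha$, add these ordinals and their ladders one at a time, and then add the remaining generators $b_\xi$ with $\xi<\beta$. Each of these ladders has countable intersection with~$\alpha$ and with each of the countably many ladders added before it. So by Lemma~\ref{lem:twist} all the successive quotients are free, which proves the claim.

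If $U$ is nonstationary, then by the claim, a club which contains~$0$ and avoids~$U$ gives a chain with free successive quotients, so $G$ is free. Conversely, if $G$ has a basis, then for club many~$\alpha$ the group $G_\alpha$ is spanned by a subset of that basis. For such~$\alpha$ the group $G_{\alpha+1}/G_\alpha$ is free, so $\alpha\notin U$. Thus $G$ is free if and only if $U_x$ is nonstationary, that is, if and only if $x\in A$.

Finally, $G_\alpha$ depends only on $x\rest\alpha$, so Lemma~\ref{lem:continuity} gives a continuous reduction. If $A$ is $\Sigma^1_1$, then $U_x\cap\alpha$ is $\w_2$-computable from $x\rest\alpha$. So are the group $G_\alpha\in H(\w_2)$ and the embeddings of the earlier groups into it, using $P$ and $\seq{r_i}$ as parameters. Choosing the surjections and the listing in Lemma~\ref{lem:continuity} by means of Fact~\ref{fact:pfa}(3) then makes the reduction $\w_2$-computable.
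\end{proof}


\begin{thebibliography}{99}

\bibitem{AHKM} D.~Asper\'o, T.~Hyttinen, V.~Kulikov and M.~Moreno. Reducibility of equivalence relations arising from nonstationary ideals under large cardinal assumptions. \emph{Notre Dame J. Form. Log.} 60 (2019).

\bibitem{BMR} J.~Baumgartner, J.~Malitz and W.~Reinhardt. Embedding trees in the rationals. \emph{Proc. Nat. Acad. Sci. U.S.A.} 67 (1970).

\bibitem{CV} A.~E.~Caicedo and B.~Veli\v{c}kovi\'c. The bounded proper forcing axiom and well orderings of the reals. \emph{Math. Res. Lett.} 13 (2006).

\bibitem{Cal} F.~Calderoni. The complexity of the embeddability relation between torsion-free abelian groups of uncountable size. \emph{J. Symb. Log.} 83 (2018). arXiv:1704.03392.

\bibitem{CL} S.~Cox and P.~L\"ucke. Forcing axioms and the complexity of non-stationary ideals. \emph{Monatsh. Math.} 199 (2022).

\bibitem{CHT} G.~Crittenden and M.~Harrison-Trainor. On the Borel completeness of torsion-free abelian groups and a Slaman--Wehner degree spectrum. arXiv:2610.05451 (2026).

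\bibitem{DS} K.~J.~Devlin and S.~Shelah. A weak version of $\diamondsuit$ which follows from $2^{\aleph_0}<2^{\aleph_1}$. \emph{Israel J. Math.} 29 (1978).

\bibitem{DM} R.~Downey and A.~Montalb\'an. The isomorphism problem for torsion-free abelian groups is analytic complete. \emph{J. Algebra} 320 (2008).

\bibitem{Eda} K.~Eda. Cardinality restrictions of preradicals. In \emph{Abelian Group Theory}, Contemp. Math. 87, Amer. Math. Soc., 1989.

\bibitem{Eklof} P.~C.~Eklof. On the existence of $\kappa$-free abelian groups. \emph{Proc. Amer. Math. Soc.} 47 (1975).

\bibitem{EFS} P.~C.~Eklof, M.~Foreman and S.~Shelah. On invariants for $\w_1$-separable groups. \emph{Trans. Amer. Math. Soc.} 347 (1995).

\bibitem{EM} P.~C.~Eklof and A.~H.~Mekler. \emph{Almost Free Modules: Set-theoretic Methods}. Revised edition, North-Holland, 2002.

\bibitem{FMR} G.~Fernandes, M.~Moreno and A.~Rinot. Inclusion modulo nonstationary. \emph{Monatsh. Math.} 192 (2020).

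\bibitem{FFKM} E.~Fokina, S.-D.~Friedman, J.~Knight and R.~Miller. Classes of structures with universe a subset of $\w_1$. \emph{J. Logic Comput.} 23 (2013).

\bibitem{FHK} S.-D.~Friedman, T.~Hyttinen and V.~Kulikov. Generalized descriptive set theory and classification theory. \emph{Mem. Amer. Math. Soc.} 230 (2014).

\bibitem{FWZ} S.-D.~Friedman, L.~Wu and L.~Zdomskyy. $\Delta_1$-definability of the non-stationary ideal at successor cardinals. \emph{Fund. Math.} 229 (2015).

\bibitem{GS} R.~G\"obel and S.~Shelah. $\aleph_n$-free modules with trivial duals. \emph{Results Math.} 54 (2009).

\bibitem{GTW} N.~Greenberg, D.~Turetsky and L.~B.~Westrick. Finding bases of uncountable free abelian groups is usually difficult. \emph{Trans. Amer. Math. Soc.} 370 (2018). arXiv:1709.02326.

\bibitem{HK} T.~Hyttinen and V.~Kulikov. On $\Sigma^1_1$-complete equivalence relations on the generalized Baire space. \emph{MLQ Math. Log. Q.} 61 (2015).

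\bibitem{HKM} T.~Hyttinen, V.~Kulikov and M.~Moreno. On $\Sigma^1_1$-completeness of quasi-orders on $\kappa^\kappa$. \emph{Fund. Math.} 251 (2020).

\bibitem{HR} T.~Hyttinen and M.~Rautila. The canary tree revisited. \emph{J. Symbolic Logic} 66 (2001).

\bibitem{Jensen} R.~B.~Jensen. The fine structure of the constructible hierarchy. \emph{Ann. Math. Logic} 4 (1972).

\bibitem{MS} A.~H.~Mekler and S.~Shelah. The canary tree. \emph{Canad. Math. Bull.} 36 (1993).

\bibitem{MV} A.~H.~Mekler and J.~V\"a\"an\"anen. Trees and $\Pi^1_1$-subsets of ${}^{\w_1}\w_1$. \emph{J. Symbolic Logic} 58 (1993).

\bibitem{MMR} H.~Mildenberger and L.~Motto Ros. Uncountable structures are not classifiable up to bi-embeddability. \emph{J. Math. Log.} 20 (2020).

\bibitem{PS} G.~Paolini and S.~Shelah. Torsion-free abelian groups are Borel complete. \emph{Ann. of Math. (2)} 199 (2024).

\bibitem{Sh44} S.~Shelah. Infinite abelian groups, Whitehead problem and some constructions. \emph{Israel J. Math.} 18 (1974).

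\bibitem{Sh883} S.~Shelah. $\aleph_n$-free abelian group with no non-zero homomorphisms to $\Z$. \emph{Cubo} 9 (2007).

\bibitem{SV} S.~Shelah and P.~V\"ais\"anen. The number of $L_{\infty\kappa}$-equivalent nonisomorphic models for $\kappa$ weakly compact. \emph{Fund. Math.} 174 (2002).

\bibitem{VW} M.~Viale and C.~Wei\ss. On the consistency strength of the proper forcing axiom. \emph{Adv. Math.} 228 (2011).

\end{thebibliography}

\end{document}
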